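\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathtools,geometry,esint,stmaryrd}
\usepackage[colorlinks,citecolor=blue,linkcolor=blue]{hyperref}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{corollary}{Corollary}[section]
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newtheorem{remark}{Remark}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\s}{\mathbb{S}}
\newcommand{\Hh}{\mathcal{H}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\Sing}{\operatorname{Sing}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\res}{\mathbin{\llcorner}}
\renewcommand{\d}{\mathrm{d}}
\newcommand{\eps}{\varepsilon}

\begin{document}

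\title[Non-integral concentration for maps to $\s^1$]{Non-integral energy concentration for maps to the circle}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
As $p\nearrow2$, the normalised energy of stationary $p$-harmonic maps from a closed manifold $M^n$ to $\s^1$ concentrates on a stationary varifold of codimension two. Stern, who proved this, showed that the varifold is integral if $n=2$ and left the other dimensions open. We prove that for every $n\geq3$ the set of possible densities is exactly $\{1\}\cup[2,\infty)$. All these values occur on the round sphere. For $n=3$, the non-integral examples are maps of least energy with a smooth torus knot as prescribed singular set. The symmetry of these knots also yields non-integral limits on the round $\s^3$ for the Ginzburg--Landau equation and for stationary fractional harmonic maps.
\end{abstract}

\maketitle

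\section{Introduction}

\subsection{Relaxed energies and the integrality problem}
A map to the circle that winds around a submanifold of codimension two has infinite Dirichlet energy. Following Bethuel, Brezis and H\'elein \cite{BBH}, one studies such maps through relaxations of the energy. The simplest one, analysed in the plane by Hardt and Lin \cite{HL95}, is
\[
E_p(u)=\int_M|\d u|^p,\qquad u\colon M\to\s^1,\quad 1<p<2.
\]
We write
\[
\eta\coloneqq 2-p,\qquad \mu_u\coloneqq\frac{\eta}{2\pi}|\d u|^p\vol_g,
\]
so that a singularity of degree one carries unit density in the limit $p\to2$.

\medskip

The asymptotics of critical points were described by Stern \cite{Ste20}. Let $(M^n,g)$ be closed and oriented, let $p_k\nearrow2$, and let $u_k$ be stationary $p_k$-harmonic maps with $\sup_k\mu_{u_k}(M)<\infty$. Then, along a subsequence,
\begin{equation}\label{eq: Stern}
\mu_{u_k}\rightharpoonup\theta\,\Hh^{n-2}\res\Sigma+|h|^2\vol_g .
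\end{equation}
Here $h$ is a harmonic one-form, and $\theta\,\Hh^{n-2}\res\Sigma$ is the weight of a stationary rectifiable varifold with support $\Sigma$ and density $\theta\geq1$. The singular sets $\Sing(u_k)$ converge to $\Sigma$ in the Hausdorff sense. Stern also proved that $\theta$ is an integer when $n=2$. Whether this holds for $n\geq3$ was left open in \cite{Ste20}, and is the problem we settle here.

\medskip

Other models give different answers to the same question. The limit is integral for the self-dual abelian Higgs equations \cite{PS21}. For the Ginzburg--Landau equation, Pigati and Stern \cite{PS23} showed that the densities fill $\{1\}\cup[2,\infty)$. Their examples live in Euclidean balls. They are blow-downs of the helical solutions that D\'avila, del Pino, Medina and Rodiac \cite{DDMR} constructed by gluing smooth vortices. Both this construction and the proof of the gap in \cite{PS23} rely on the vortex core and the potential term, which are absent from $E_p$.

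\subsection{Main results}
Our first result is that integrality fails, even on the round sphere.

\medskip

\noindent{\bf Theorem A.} Let $n\geq3$, let $m\geq2$ be an integer and let $\theta\in(m,m^2)$. For every $p<2$ close to $2$ there is a stationary $p$-harmonic map $u_p\colon\s^n\to\s^1$ such that
\[
\mu_{u_p}\rightharpoonup\theta\,\Hh^{n-2}\res\s^{n-2}\qquad\text{as }p\to2,
\]
where $\s^{n-2}$ is a great sphere. If $n=3$, then $\Sing(u_p)$ is a smooth torus knot and $u_p$ has the least energy among all maps with the same distributional Jacobian.

\medskip

The intervals $(m,m^2)$ cover $(2,\infty)$. Our second result shows that nothing can be added between $1$ and $2$.

\medskip

\noindent{\bf Theorem B.} Let $n\geq3$. The density in \eqref{eq: Stern} satisfies
\[
\theta(x)\in\{1\}\cup[2,\infty)\qquad\text{for $\Hh^{n-2}$-a.e. }x\in\Sigma,
\]
and each of these values is attained on the round $\s^n$.

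\medskip

We make two observations.
\begin{itemize}
\item The metric is fixed and analytic, and $\s^n$ carries no nonzero harmonic one-form. The loss of integrality is therefore unrelated to the diffuse term in \eqref{eq: Stern}.
\item The two theorems determine all the limiting energy levels on $\s^3$. They form the set $\{0,2\pi\}\cup[4\pi,\infty)$, see Appendix \ref{app}.
\end{itemize}

\medskip

The same phenomenon occurs for two other relaxations. For $v\colon M\to\C$ and $u\colon M\to\s^1$ consider the energy densities
\[
e_\eps(v)\coloneqq\frac{|\d v|^2}2+\frac{(1-|v|^2)^2}{4\eps^2},\qquad
e^s(u)(x)\coloneqq\frac12\int_M|u(x)-u(y)|^2K_s(x,y)\,\d y,
\]
where $K_s$ is the kernel of $(-\Delta)^s$, see \cite{CFS}. We call $u\in H^s(M,\s^1)$ a stationary fractional harmonic map if it is critical for $\int_Me^s(u)$ under both outer and inner variations.

\medskip

\noindent{\bf Theorem C.} Let $\theta>2$ and let $\gamma$ be a great circle of the round $\s^3$. There are solutions $v_\eps\colon\s^3\to\C$ of $-\eps^2\Delta v=(1-|v|^2)v$ and stationary fractional harmonic maps $u_s\in H^s(\s^3,\s^1)$ such that
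\[
\frac{e_\eps(v_\eps)}{\pi|\log\eps|}\vol\rightharpoonup\theta\,\Hh^1\res\gamma,\qquad
\frac{2-2s}{2\pi}e^s(u_s)\vol\rightharpoonup\theta\,\Hh^1\res\gamma
\]
as $\eps\to0$ and $s\to1$, respectively.

\medskip

We are not aware of earlier non-integral examples for Ginzburg--Landau on a closed manifold, nor of any in the fractional case.

\subsection{The method and earlier work}
The construction rests on an idea of Badran \cite{Bad24}. Once the singular set $\Gamma$ is prescribed, the competitors in a topological sector differ from a fixed map by a real phase, and minimising $E_p$ becomes a convex scalar problem. He showed that, for fixed $\Gamma$, the least energy equals $2\pi\Hh^{n-2}(\Gamma)/\eta$ plus a bounded term containing a Coulomb-type self-interaction of $\Gamma$. This interaction makes parallel strands repel each other, as is also known for Ginzburg--Landau filaments \cite{DK08,CJ17}.

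\medskip

We nest this convex problem inside a second minimisation, over the radius $a$ of an $(m,N)$ torus knot winding around a great circle. Length pulls the $m$ strands together and the interaction pushes them apart. This produces an optimal radius, and symmetry makes the corresponding map stationary. The interaction has size $m(m-1)\log(1/a)$, so it becomes of leading order when $N$, and hence $1/a$, is exponentially large in $1/\eta$. If $N^{-\eta}\to\tau\in(0,1)$, the limit density is
\begin{equation}\label{eq: Theta}
\Theta(\tau)\coloneqq m\tau+m^2(1-\tau).
\end{equation}
The observation that tightly wound helices produce intermediate densities is due to Pigati and Stern \cite{PS23}. Here the helices are found by minimisation, with no gluing.

\medskip

Theorem B uses the mechanism behind the Hodge decomposition in \cite{Ste20,Bad24}: the one-form $ju$ is controlled by its differential, which records the singular set, and by its codifferential, which is governed by the equation. This gives a gradient bound uniform in $p$. We then follow the singular set through all relevant scales near a well chosen two-dimensional slice, as in the blow-up analysis of Lin \cite{Lin99} and in \cite{PS23}.

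\medskip

We make no claim on the Morse index of our examples. We also do not know whether the maps $u_s$ minimise among \emph{all} maps with their singular set, as would be needed to relate them to the fractional mass of Serra \cite{Ser24,CFP24,CFP26}. For the analogous $p$-mass, see Remark \ref{rem: mass}.

\subsection{Plan of the paper}
\begin{itemize}
\item Section \ref{sec: prelim} collects the known facts that we use.
\item Section \ref{sec: knots} contains the construction of Theorem A.
\item In Section \ref{sec: gap} we prove the gradient bound and Theorem B.
\item In Section \ref{sec: other} we prove Theorem C.
\item Appendix \ref{app} describes the limiting energy levels on $\s^3$.
\end{itemize}

\section{Stationary maps and the distributional Jacobian}\label{sec: prelim}

\subsection{Prescribing the singular set}
For $a,b\in\C$ let $a\times b=a^1b^2-a^2b^1$. Given a bounded map $u\in W^{1,p}(M,\C)$, we set $ju\coloneqq u\times\d u$ and define the distributional Jacobian by $Ju\coloneqq\d ju$. For $\s^1$-valued maps,
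\[
|ju|=|\d u|,\qquad j(uv)=ju+jv,\qquad j(e^{i\varphi})=\d\varphi .
\]
If $0$ is a regular value of a smooth map $F\colon M\to\C$ and $\Gamma=F^{-1}(0)$ is suitably oriented, then $J(F/|F|)=2\pi\star\llbracket\Gamma\rrbracket$. We identify one-forms and vector fields through the metric.

\begin{definition}
A map $u\in W^{1,p}(M,\s^1)$ is stationary $p$-harmonic if
\begin{gather}
\int_M|ju|^{p-2}\langle ju,\d\varphi\rangle=0,\label{eq: outer}\\
\delta E_p(u)[X]\coloneqq\int_M|ju|^p\operatorname{div}X-p|ju|^{p-2}\langle\nabla_{ju}X,ju\rangle=0\label{eq: inner}
\end{gather}
for all smooth functions $\varphi$ and vector fields $X$. Its singular set $\Sing(u)$ is the complement of the largest open set on which $u$ is continuous.
\end{definition}

If $\Phi_t$ is the flow of $X$, then $\delta E_p(u)[X]$ is the derivative of $E_p(u\circ\Phi_t^{-1})$ at $t=0$. The next lemma is the reduction of \cite[\S4.2]{Bad24} in the case of a single sector.

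\begin{lemma}\label{lem: sector}
Let $M$ be closed and connected with $b_1(M)=0$, and let $v\in W^{1,p}(M,\s^1)$. Then
\[
\{u\in W^{1,p}(M,\s^1):Ju=Jv\}=\{e^{i\varphi}v:\varphi\in W^{1,p}(M,\R)\}.
\]
The energy $E_p$ has a minimiser $u$ in this class. The form $ju$ is unique and satisfies \eqref{eq: outer}.
\end{lemma}
\begin{proof}
If $Ju=Jv$, then $j(u\bar v)$ is a closed $L^p$ form, hence equal to $\d\varphi$ for some $\varphi\in W^{1,p}$. Thus $u\bar ve^{-i\varphi}$ is constant. The opposite inclusion is clear. We are left with minimising the strictly convex functional $\int|\cdot|^p$ on the closed affine subspace $jv+\d W^{1,p}$ of $L^p$.
\end{proof}

\subsection{Monotonicity and regularity}
From now on $p\in[\frac74,2)$. We use three known facts about stationary $p$-harmonic maps. The constants $C$, $\alpha\in(0,1)$ and $r_0<\frac14\operatorname{inj}(M)$ depend only on $(M,g)$.
\begin{enumerate}
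\item[(F1)] The function $r\mapsto e^{Cr}r^{p-n}\mu_u(B_r(x))$ is nondecreasing on $(0,4r_0]$, see \cite{HL87,Ste20}.
\item[(F2)] If $x\in\Sing(u)$, then by \cite{Ste20}
\[
\lim_{r\to0}r^{p-n}\mu_u(B_r(x))\geq\int_{B_1^{n-2}}(1-|y|^2)^{\eta/2}\,\d y .
\]
As $p\to2$, the right-hand side tends to $\omega\coloneqq|B_1^{n-2}|$.
\item[(F3)] If $r\leq r_0$ and $B_r(x)\cap\Sing(u)=\emptyset$, then the phase of $u$ is a $p$-harmonic function in $B_r(x)$. By \cite{DiB,Tol}, in normal coordinates,
\[
\sup_{B_{r/2}(x)}|ju|+r^\alpha[ju]_{C^\alpha(B_{r/2}(x))}\leq C\Big(\fint_{B_r(x)}|ju|^p\Big)^{1/p}.
\]
\end{enumerate}

\section{Torus knots and non-integral densities}\label{sec: knots}

\subsection{The knots and their energy}
We write the points of $\s^3\subset\C^2$ as $(z,w)=(\sin r\,e^{i\phi},\cos r\,e^{i\psi})$, with $0\leq r\leq\pi/2$. Then
\[
g=\d r^2+\sin^2r\,\d\phi^2+\cos^2r\,\d\psi^2 .
\]
Let $\gamma\coloneqq\{r=0\}$. Near $\gamma$ we also use the coordinate $\zeta=re^{i\phi}$, in which $g=(1+O(r^2))(|\d\zeta|^2+\d\psi^2)$.

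Fix $m\geq2$ and let $N$ be a large integer prime to $m$. In this section constants depend only on $m$. The torus $\T^2$ acts by translations of $(\phi,\psi)$, and we consider the closed subgroup
\[
G\coloneqq\{(\phi_0,\psi_0)\in\T^2:e^{im\phi_0}=e^{iN\psi_0}\}.
\]
A map $v\colon\s^3\to\C$ is called \emph{equivariant} if
\begin{equation}\label{eq: equiv}
v(r,\phi+\phi_0,\psi+\psi_0)=e^{im\phi_0}v(r,\phi,\psi)\qquad\text{for all }(\phi_0,\psi_0)\in G .
\end{equation}
For $0<a<1/2$, the $G$-orbit of the point $(a,0,0)$ is the torus knot
\[
\Gamma_a\coloneqq\{r=a,\ e^{im\phi}=e^{iN\psi}\}.
\]
Choose a smooth $\chi\colon[0,\infty)\to[0,1]$ equal to $1$ on $[0,2]$ and to $0$ on $[3,\infty)$. Set
\[
F_a\coloneqq(\zeta/a)^m-\chi(r/a)e^{iN\psi},\qquad
v_a\coloneqq\begin{cases}F_a/|F_a|&\text{if }r\leq3a,\\ e^{im\phi}&\text{if }r\geq3a.\end{cases}
\]
The map $v_a$ is equivariant, and $\Gamma_a$ is the regular zero set of $F_a$. We orient it so that $Jv_a=2\pi\star\llbracket\Gamma_a\rrbracket$, and define
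\[
\A_a\coloneqq\{u\in W^{1,p}(\s^3,\s^1):Ju=Jv_a\},\qquad f(a)\coloneqq\min_{u\in\A_a}\mu_u(\s^3).
\]
The function $f$ is continuous. Indeed, if $a'$ is close to $a$, then $\Gamma_{a'}$ is the image of $\Gamma_a$ under a diffeomorphism that is $C^1$-close to the identity.

On each disc $\{\psi=\text{const},\,r\leq3a\}$, let $\delta$ be the distance from $\zeta/a$ to the set of $m$-th roots of $e^{iN\psi}$. Near these roots $F_a$ is holomorphic in $\zeta$, with simple zeros. Hence $|\nabla_\zeta v_a|\leq a^{-1}(1/\delta+C)$ and $|\partial_\psi v_a|\leq N/|F_a|\leq CN/\delta$. If $Na\leq1$, it follows that
\begin{equation}\label{eq: dva}
|\d v_a|\leq\frac1a\Big(\frac{1+CNa}{\delta}+C\Big)\qquad\text{in }\{r\leq3a\}.
\end{equation}

\begin{lemma}\label{lem: bounds}
If $Na\leq\eta$, then
\begin{equation}\label{eq: upper}
f(a)\leq2\pi\big[ma^\eta+m^p(1-\sin^\eta3a)\big]+C\eta .
\end{equation}
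For all small $a$, all $u\in\A_a$ and all $\varrho\in(2a,\pi/2]$,
\begin{align}
\mu_u(\{r<\varrho\})&\geq2\pi\big[(1-Ca^2)\,m\,(a/m)^\eta+m^p(\sin^\eta\varrho-\sin^\eta2a)\big],\label{eq: lower1}\\
\mu_u(\{r<a\})&\geq\eta N^pa^2.\label{eq: lower2}
\end{align}
\end{lemma}
\begin{proof}
If $Na\leq\eta$, then \eqref{eq: dva} gives $|\d v_a|^p\leq a^{-p}((1+C\eta)\delta^{-p}+C\delta^{-1})$. Integrating, we find $\mu_{v_a}(\{r<3a\})\leq2\pi ma^\eta+C\eta$. For $r>3a$ we have $|\d v_a|=m/\sin r$, and
\begin{equation}\label{eq: shell}
\frac{\eta}{2\pi}\int_{\{r_1<r<r_2\}}\Big(\frac m{\sin r}\Big)^p=2\pi m^p(\sin^\eta r_2-\sin^\eta r_1).
\end{equation}
This proves \eqref{eq: upper}.

Let $u\in\A_a$. By Lemma \ref{lem: sector} and Fubini's theorem, $u$ and $v_a$ have the same degree on almost every circle of each of the families used below. On a circle of length $2\pi t$ where the degree is $d$, H\"older's inequality gives $\int|\d u|^p\geq2\pi t\,(|d|/t)^p$.

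The degree is $m$ on the $\phi$-circles with $r>2a$. By \eqref{eq: shell}, this gives the second term of \eqref{eq: lower1}. In each disc $\{\psi=\text{const}\}$, the $m$ discs of radius $a/m$ around the zeros of $F_a$ are disjoint and contained in $\{r<2a\}$. They are foliated by circles of degree one. This gives the first term, since $\eta\int_0^{a/m}t^{1-p}\d t=(a/m)^\eta$.

Finally, the degree is $N$ on the $\psi$-circles with $r<a$. Therefore
\[
\mu_u(\{r<a\})\geq2\pi\eta N^p\int_0^a\sin r\cos^{1-p}r\,\d r\geq\eta N^pa^2.\qedhere
\]
\end{proof}

\subsection{The outer minimisation}
The next statement is a form of the principle of symmetric criticality \cite{Pal}.

\begin{proposition}\label{prop: stationary}
Let $a$ be a local minimum point of $f$, and let $u$ minimise $E_p$ in $\A_a$. Then $ju$ is $G$-invariant, $u$ is stationary $p$-harmonic, and $\Sing(u)=\Gamma_a$.
\end{proposition}
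\begin{proof}
Equation \eqref{eq: outer} holds by Lemma \ref{lem: sector}. The form $jv_a$ is $G$-invariant, so the same is true of $ju$, by uniqueness. Consequently $\delta E_p(u)[X]$ does not change when $X$ is averaged over $G$, and it suffices to check \eqref{eq: inner} for $G$-invariant fields.

The flow $\Phi_t$ of such a field maps $G$-orbits to $G$-orbits. Hence $\Phi_t(\Gamma_a)=R_t(\Gamma_{a(t)})$ as oriented curves, where $R_t\in\T^2$ tends to the identity and $a(t)\to a$ as $t\to0$. Thus $u\circ\Phi_t^{-1}\circ R_t\in\A_{a(t)}$. Since $R_t$ is an isometry, for small $|t|$ we get
\[
\frac\eta{2\pi}E_p(u\circ\Phi_t^{-1})\geq f(a(t))\geq f(a)=\frac\eta{2\pi}E_p(u).
\]
This proves \eqref{eq: inner}. Away from $\Gamma_a$, the map $u=e^{i\varphi}v_a$ has a local $W^{1,p}$ phase, which is $p$-harmonic and therefore continuous. Near a point of $\Gamma_a$ the map cannot be continuous, because $Ju\neq0$ there.
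\end{proof}

\begin{theorem}\label{thm: S3}
Let $\tau\in(0,1)$, and choose $N=N(p)$ prime to $m$ so that $N^{-\eta}\to\tau$ as $p\to2$. For $p$ close to $2$, the function $f$ has a local minimum point $a_p$ such that the minimisers $u_p\in\A_{a_p}$ satisfy
\[
\mu_{u_p}\rightharpoonup\Theta(\tau)\,\Hh^1\res\gamma .
\]
\end{theorem}
\begin{proof}
Consider the radii
\[
a_-\coloneqq N^{-2},\qquad a_*\coloneqq\eta/N,\qquad a_+\coloneqq1/(\eta N).
\]
Since $N$ is exponentially large in $1/\eta$, we have $a_-<a_*<a_+\to0$. Since $\eta^\eta\to1$, we have $a_-^\eta\to\tau^2$, while $a_*^\eta$ and $a_+^\eta$ tend to $\tau$. The three estimates of Lemma \ref{lem: bounds} give, in order,
\[
\limsup_{p\to2}f(a_*)\leq2\pi\Theta(\tau),\qquad
\liminf_{p\to2}f(a_-)\geq2\pi\Theta(\tau^2),\qquad
f(a_+)\geq\frac{N^{-\eta}}\eta\to\infty .
\]
The function $\Theta$ is strictly decreasing. Hence, for $p$ close to $2$, the minimum of $f$ on $[a_-,a_+]$ is attained at an interior point $a_p$.

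Let $\mu$ be a limit of $\mu_{u_p}$ along a sequence for which $a_p^\eta\to\tau'$. Then $\tau'\leq\tau$ and $\mu(\s^3)\leq2\pi\Theta(\tau)$. On the other hand, \eqref{eq: lower1} gives
\[
\mu(\{r\leq\varrho\})\geq2\pi\Theta(\tau')\geq2\pi\Theta(\tau)\qquad\text{for every }\varrho>0 .
\]
So $\mu$ is carried by $\gamma$ and has mass $2\pi\Theta(\tau)$. By $G$-invariance, the $\psi$-marginal of each $\mu_{u_p}$ is uniform. Thus $\mu=\Theta(\tau)\Hh^1\res\gamma$.
\end{proof}

\begin{remark}\label{rem: mass}
Let $\mathbb M_p(\Gamma)\coloneqq\min\{E_p(u):Ju=2\pi\star\llbracket\Gamma\rrbracket\}$ be the $p$-mass considered in \cite{Bad24}. The knots $\Gamma_{a_p}$ are critical for it. Indeed, $\mathbb M_p(\Phi_t(\Gamma_{a_p}))$ is the minimum over $u\in\A_{a_p}$ of
\[
E_p(u\circ\Phi_t^{-1})=E_p(u)+t\,\delta E_p(u)[X]+O(t^2)E_p(u).
\]
By uniform convexity, the minimising forms tend to $ju_p$ in $L^p$ as $t\to0$. The derivative at $t=0$ is therefore $\delta E_p(u_p)[X]=0$.
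\end{remark}

\subsection{Proof of Theorem A}
As $\tau$ ranges over $(0,1)$, the value $\Theta(\tau)$ ranges over $(m,m^2)$. The case $n=3$ thus follows from Proposition \ref{prop: stationary} and Theorem \ref{thm: S3}.

For $n\geq4$, write the points of $\s^n$ as $(x',x'')\in\R^4\times\R^{n-3}$ and set $U_p\coloneqq u_p(x'/|x'|)$. Let $\rho=|x'|$. The region $\{\rho>0\}$ is the product $H\times\s^3$ with metric $g_H+\rho^2g_{\s^3}$, where $H$ is an open hemisphere of dimension $n-3$. Hence $U_p\in W^{1,p}(\s^n,\s^1)$ and
\[
\mu_{U_p}=\rho^{3-p}\vol_H\otimes\,\mu_{u_p}\rightharpoonup\theta\rho\vol_H\otimes\,(\Hh^1\res\gamma)=\theta\,\Hh^{n-2}\res\{z=0\}.
\]

It remains to check stationarity. Consider first test functions and fields supported in $\{\rho>0\}$. Equation \eqref{eq: outer} follows by integrating the same equation for $u_p$ over $H$. So does \eqref{eq: inner} for fields tangent to the fibres $\s^3$. The flow of a field orthogonal to the fibres leaves $U_p$ unchanged, so \eqref{eq: inner} holds for these fields too.

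A general test function or field can be cut off in $\{\rho<t\}$. The error is at most $Ct^{-1}\int_{\{\rho<t\}}(1+|\d U_p|^p)=O(t^{3-p})$, which vanishes as $t\to0$.\qed

\begin{remark}\label{rem: endpoints}
The density $2$ is obtained from Theorem A by a diagonal argument. The density $1$ is obtained from the map $z/|z|$ on $\s^3$, extended to $\s^n$ as above. This map satisfies \eqref{eq: outer}, so by convexity it has least energy for its Jacobian. Every $\T^2$-invariant flow preserves $\gamma$, and stationarity follows as in Proposition \ref{prop: stationary}.
\end{remark}

\section{The gradient bound and the density gap}\label{sec: gap}

\subsection{Estimates uniform in $p$}
Fix a radial mollifier $\beta\in C_c^\infty(B_1)$ and let $\beta_t=t^{-n}\beta(\cdot/t)$. The next lemma is a version of the Jacobian estimate of Jerrard and Soner \cite{JS02}. Related bounds for stationary maps appear in \cite{Ste20}.

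\begin{lemma}\label{lem: Jacobian}
Let $u\in W^{1,p}(B_4,\s^1)$, with $B_4\subset\R^n$ and $\eta\int_{B_4}|\d u|^p\leq\Lambda$. Then $|\langle Ju,\xi\rangle|\leq C(n,\Lambda)\|\xi\|_{C^1}$ for every two-form $\xi\in C_c^1(B_2)$.
\end{lemma}
\begin{proof}
For $t\leq1$ let $u_t=\beta_t*u$ and $A_t=B_2\cap\{|u_t|\leq1/2\}$. Let $\mathcal M$ be the maximal function of $|\d u|\mathbf 1_{B_4}$. By the Poincar\'e inequality, $1-|u_t|\leq Ct\mathcal M$ in $B_2$. Hence
\[
\int_0^1t^{-p}|A_t|\frac{\d t}t\leq\int_0^\infty t^{-p}|\{\mathcal M\geq c/t\}|\frac{\d t}t\leq C\int\mathcal M^p\leq\frac C\eta .
\]
So there is $t\in[e^{-2/\eta},e^{-1/\eta}]$ with $|A_t|\leq Ct^p\leq Ce^2t^2$.

Let $v=\Pi(u_t)$, where $\Pi\colon\C\to\C$ is smooth and $\Pi(b)=b/|b|$ for $|b|\geq1/2$. In $B_2$, the form $Jv=2\,\d v^1\wedge\d v^2$ vanishes outside $A_t$ and is bounded by $Ct^{-2}$. Thus $\|Jv\|_{L^1(B_2)}\leq C$. Moreover,
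\[
ju-jv=(u-v)\times\d(u+v)-\d(u\times v),
\]
and $\int_{B_2}|u-v|^{p'}\leq C\int_{B_2}|u-u_t|^p\leq Ct^p/\eta$. By H\"older's inequality,
\[
|\langle Ju-Jv,\xi\rangle|\leq Ct^{p-1}\eta^{-1}\|\xi\|_{C^1}\leq C\|\xi\|_{C^1}.\qedhere
\]
\end{proof}

\begin{proposition}\label{prop: gradient}
Let $u\colon M\to\s^1$ be stationary $p$-harmonic with $\mu_u(M)\leq\Lambda$, and let $d(x)\coloneqq\min\{r_0,\dist(x,\Sing(u))\}$. Then
\[
|\d u|\leq C(M,\Lambda)\big(d^{-1}+\eta^{-1/p}\big)\qquad\text{in }M\setminus\Sing(u).
\]
\end{proposition}
\begin{proof}
Fix $x\in M$ and use normal coordinates centred at $x$. Let $\bar\jmath(r)\coloneqq\int\beta_r\,ju\in\R^n$, where the integral is Euclidean. We first show that
\begin{equation}\label{eq: mean}
|\bar\jmath(r)|\leq C(r^{-1}+\eta^{-1/p})\qquad\text{for }r\leq r_0 .
\end{equation}

Let $\tilde u=u(r\,\cdot)$ and $j=j\tilde u$. On $B_4$ the rescaled metric is Euclidean up to $O(r^2)$, and $\eta\int_{B_4}|j|^p\leq C$ by (F1). The elementary inequality $|t^{p-1}-t|\leq C\eta(1+t^p)$, valid for $t\geq0$, shows that $|j|^{p-2}j-j$ is bounded in $L^1(B_4)$. Together with \eqref{eq: outer}, this gives
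\begin{equation}\label{eq: div}
\Big|\int j\cdot\nabla\varphi\Big|\leq C(1+r^2\eta^{-1/p})\|\varphi\|_{C^1}\qquad\text{for }\varphi\in C_c^1(B_2).
\end{equation}

The function $\beta-\beta_2$ is radial and has zero integral. Hence it equals $\Delta\Psi$ for some $\Psi\in C_c^\infty(B_2)$. With Euclidean operators, the components of $r(\bar\jmath(r)-\bar\jmath(2r))$ are
\[
\int j_i\,\Delta\Psi=-\int\big\langle j,(\d\d^*+\d^*\d)(\Psi\,\d x^i)\big\rangle .
\]
We estimate the first term by \eqref{eq: div} and the second by Lemma \ref{lem: Jacobian}, and find
\[
|\bar\jmath(r)-\bar\jmath(2r)|\leq C(r^{-1}+r\eta^{-1/p}).
\]
For $r\in[r_0,2r_0]$, H\"older's inequality gives $|\bar\jmath(r)|\leq C\eta^{-1/p}$. Summing over dyadic scales proves \eqref{eq: mean}.

Now let $Q\coloneqq\sup|\d u|/(d^{-1}+\eta^{-1/p})$, which is finite by (F1) and (F3). Let $x\notin\Sing(u)$, $d=d(x)$ and $\epsilon\leq1/4$. By (F3) on $B_{d/2}(x)$,
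\[
|ju(x)-\bar\jmath(\epsilon d)|\leq C\epsilon^\alpha\sup_{B_{d/2}(x)}|\d u|\leq C\epsilon^\alpha Q\,(d^{-1}+\eta^{-1/p}).
\]
With \eqref{eq: mean}, this yields $Q\leq C/\epsilon+C\epsilon^\alpha Q$. We conclude by choosing $\epsilon$ small.
\end{proof}

\subsection{Blow-ups}
Let $u_k$ be as in \eqref{eq: Stern}, with $n\geq3$. We often drop the index from $p_k$ and $\eta_k$. Write the points of $\R^n$ as $(y,\zeta)\in\R^{n-2}\times\C$. Let $P=\{\zeta=0\}$ and $\phi=\arg\zeta$, and denote discs in $\C$ by $D_t$.

A \emph{blow-up sequence at scales $\lambda_k\to0$} is a sequence $w_k=u_k(x_k+\lambda_k\,\cdot)$, where $u_k$ is read in a fixed system of normal coordinates and $x_k\to0$. These maps are stationary for rescaled metrics, which converge smoothly to the Euclidean one on compact sets. The measures $\mu_{w_k}$ are computed in the rescaled metrics, so that
\[
\mu_{w_k}(A)=\lambda_k^{p-n}\mu_{u_k}(x_k+\lambda_kA).
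\]
By Proposition \ref{prop: gradient}, on every compact set we have, for large $k$,
\begin{equation}\label{eq: grad}
|\d w_k|\leq\frac C{\dist(\cdot,\Sing(w_k))}+C\lambda_k\eta^{-1/p},
\end{equation}
with $C$ independent of the compact set. Sets converge in the local Hausdorff sense.

\begin{lemma}\label{lem: plane}
Let $w_k$ be a blow-up sequence with $\mu_{w_k}\rightharpoonup\nu$. Suppose that $\nu$ is invariant under translations along $P$ and that, for some $\theta<2$,
\begin{equation}\label{eq: ratio}
\omega R^{n-2}\leq\nu(\overline B_R)\leq\theta\omega R^{n-2}\qquad\text{for all }R>0 .
\end{equation}
Then $\Sing(w_k)\to P$.
\end{lemma}
\begin{proof}
Write $\nu=\mathcal L^{n-2}\otimes\nu_0$. Letting $R\to0$ and $R\to\infty$ in \eqref{eq: ratio} gives $\nu_0(\{0\})\geq1$ and $\nu_0(\C)<2$. Let $S$ be a subsequential limit of the singular sets. If $(y,\zeta)\in S$, then (F1) and (F2) imply $\nu_0(\{\zeta\})\geq1$, so $\zeta=0$. Thus $S\subset P$.

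Near a point outside $S$, the functions $\eta|\d w_k|^p$ are uniformly bounded by (F3), so $\nu$ is absolutely continuous there. Since $\nu\geq\Hh^{n-2}\res P$, we conclude that $S=P$.
\end{proof}

\begin{lemma}\label{lem: vortex}
Let $w_k$ be a blow-up sequence with $\lambda_k\eta^{-1/p}\to0$ and $\Sing(w_k)\to P$. Along a subsequence, $jw_k\to\kappa\,\d\phi$ locally uniformly in $\R^n\setminus P$, for some $\kappa\in\Z$.
\end{lemma}
\begin{proof}
By \eqref{eq: grad} and (F3), a subsequence of $jw_k$ converges locally uniformly in $\R^n\setminus P$. The limit $j$ is closed there, satisfies $|j|\leq C/|\zeta|$, and has a period $2\pi\kappa\in2\pi\Z$ around $P$.

By (F1), (F2) and a Vitali covering, the $t$-neighbourhood of $\Sing(w_k)$ meets $B_R$ in a set of volume at most $C_Rt^p$, for $t\leq1$. Since $p\geq7/4$, estimate \eqref{eq: grad} shows that $jw_k$ is bounded in $L^{3/2}(B_R)$. Hence $|jw_k|^{p-2}jw_k\to j$ in $L^1_{\rm loc}(\R^n)$, and \eqref{eq: outer} gives $\d^*j=0$ in all of $\R^n$.

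Write $j-\kappa\,\d\phi=\d H$ in $\R^n\setminus P$. Then $|\d H|\leq C/|\zeta|$, so $H$ grows at most logarithmically near $P$ and belongs to $W^{1,1}_{\rm loc}(\R^n)$. The form $\d\phi$ is also coclosed in $\R^n$, so $H$ is an entire harmonic function. Finally $\fint_{B_R}|\d H|\leq C/R$, and the mean value property gives $\d H=0$.
\end{proof}

We will also use Allard's strong constancy lemma \cite{All86}, in the following form. Let $f_k\geq0$ be integrable functions on a ball $B$, converging weakly as measures to a constant $\theta$. Suppose that $\partial_if_k=\sum_l\partial_lA^k_{il}+b^k_i$ in the sense of distributions, where $A^k,b^k\to0$ in $L^1(B)$. Then $f_k\to\theta$ in $L^1_{\rm loc}(B)$.

\begin{theorem}\label{thm: gap}
Let $w_k$ be a blow-up sequence with $\mu_{w_k}\rightharpoonup\theta\,\Hh^{n-2}\res P$ for a constant $\theta\in[1,2)$. Then $\theta=1$. Moreover, along a subsequence, $w_k$ has degree $\pm1$ on $\{0\}\times\partial D_1$.
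\end{theorem}
\begin{proof}
Let $\mu_k=\mu_{w_k}$ and $S_k=\Sing(w_k)$. By Lemma \ref{lem: plane}, $S_k\to P$. By (F1),
\begin{equation}\label{eq: density}
\mu_k(B_r(x))\leq(\theta+o(1))\,\omega r^{n-p}
\end{equation}
uniformly for $r\leq1/2$ and $x$ in a compact set. Fix $\tau\in(0,1/2)$ and set $\rho_k\coloneqq\tau^{1/\eta}$. We will compute the energy of a slab of width $\rho_k$ orthogonal to $P$. There are four steps.

\medskip

{\bf Step 1} (Choice of the slab). Split $jw_k=j_y+j_\zeta$ and let
\[
\sigma_k\coloneqq\eta|jw_k|^{p-2}|j_y|^2 .
\]
Test \eqref{eq: inner} with $X=\xi(y,\zeta)\,(0,\zeta)$, where $0\leq\xi\in C_c^\infty(\R^n)$. The terms containing a factor $\zeta$ vanish in the limit, because $\mu_k$ concentrates on $P$. We obtain
\[
\eta\int\xi\,|jw_k|^{p-2}\big(2|j_y|^2+(2-p)|j_\zeta|^2\big)\to0 .
\]
Hence $\sigma_k\to0$ in $L^1_{\rm loc}$. By Cauchy--Schwarz, also $\eta|jw_k|^{p-1}|j_y|\to0$ in $L^1_{\rm loc}$.

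Choose a cut-off $\chi\in C_c^\infty(D_{3/2})$ with $0\leq\chi\leq1$ and $\chi=1$ on $D_1$, and set
\[
f_k(y)\coloneqq\frac\eta{2\pi}\int_\C\chi\,|jw_k|^p\,\d\zeta .
\]
Testing \eqref{eq: inner} with the fields $\xi(y)\chi(\zeta)\partial_{y_i}$ shows that $f_k$ satisfies the hypotheses of Allard's lemma. Indeed, the terms $A^k$ and $b^k$ are bounded by integrals over $D_{3/2}$ of $C\eta|jw_k|^{p-1}|j_y|+o(1)\eta|jw_k|^p$. Therefore $f_k\to\theta$ in $L^1_{\rm loc}$.

By the weak $L^1$ bound for the maximal function, there are points $y_k\in B_1^{n-2}$ such that
\begin{equation}\label{eq: good}
\epsilon_k\coloneqq\sup_{0<t<1}\fint_{B^{n-2}_t(y_k)}\Big(|f_k-\theta|+\int_{D_1}\sigma_k\,\d\zeta\Big)\d y\longrightarrow0 .
\end{equation}

\medskip

{\bf Step 2} (Flatness at all scales above $\rho_k$). Let $K=\overline B{}^{n-2}_2\times\overline D_1$. Suppose that, along some subsequence,
\[
x_k=(y_k',\zeta_k)\in S_k\cap K,\qquad\rho_k\leq r_k\leq2,\qquad|y_k'-y_k|\leq r_k .
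\]
We claim that
\begin{equation}\label{eq: flat}
(S_k-x_k)/r_k\to P .
\end{equation}
Note that $\zeta_k\to0$. If $r_k$ stays away from zero, the claim follows from $S_k\to P$. So assume that $r_k\to0$. Let $\tilde w_k=w_k(x_k+r_k\,\cdot)$, and let $\nu$ be a subsequential limit of $\mu_{\tilde w_k}$. By (F1), (F2) and \eqref{eq: density}, the measure $\nu$ satisfies \eqref{eq: ratio}.

Define $\tilde\sigma_k$ from $\tilde w_k$ as in Step 1. Since $r_k^\eta\geq\tau$, estimate \eqref{eq: good} gives, for every $R$,
\[
\int_{B_R}\tilde\sigma_k=r_k^{p-n}\int_{B_{Rr_k}(x_k)}\sigma_k\leq C_R\,\epsilon_kr_k^{-\eta}\leq C_R\,\epsilon_k/\tau\to0 .
\]
Testing \eqref{eq: inner} with $\xi\,\partial_{y_i}$, for $\xi\in C_c^\infty(\R^n)$, now yields $\int\partial_{y_i}\xi\,\d\nu=0$. Thus $\nu$ is invariant along $P$, and Lemma \ref{lem: plane} proves \eqref{eq: flat}.

\medskip

{\bf Step 3} (The map in the slab). Choose $x_k=(y_k',\zeta_k)\in S_k\cap K$ minimising $\delta_k\coloneqq|y_k'-y_k|$. Since $S_k\to P$, we have $\delta_k\to0$. We claim that $\delta_k<\rho_k$ for large $k$. Otherwise \eqref{eq: flat}, with $r_k=\delta_k$, would provide points of $S_k$ at distance $o(\delta_k)$ from $(y_k,\zeta_k)$. This contradicts minimality.

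Consider the slab $Z_k\coloneqq B^{n-2}_{\rho_k}(y_k)\times D_{3/2}$ and put $t=|\zeta-\zeta_k|$. Take any sequence of points of $Z_k$ with $t\geq\rho_k$, and apply \eqref{eq: flat} with $r_k=t$. The rescaled points lie in $\overline B{}^{n-2}_2\times\partial D_1$. It follows that $\dist(\cdot,S_k)\geq t/2$ throughout $Z_k\cap\{t\geq\rho_k\}$, for large $k$. By \eqref{eq: grad},
\begin{equation}\label{eq: far}
|\d w_k|\leq Ct^{-1}+C\lambda_k\eta^{-1/p}\qquad\text{in }Z_k\cap\{t\geq\rho_k\}.
\end{equation}

In particular $w_k$ is continuous in this region. It therefore has the same degree on all the circles $\{y\}\times\partial D_t(\zeta_k)$ contained in it. Taking $t=\eta$ in \eqref{eq: far} shows that this degree is bounded. We pass to a subsequence along which it is a constant $\kappa$. Then
\begin{equation}\label{eq: near}
t\,|\d w_k|\to|\kappa|\qquad\text{uniformly in }Z_k\cap\{\rho_k\leq t\leq\eta\}.
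\end{equation}
To see this, take any sequence of points in this region and rescale around $x_k$ by $r_k=t$. Lemma \ref{lem: vortex} applies, by \eqref{eq: flat} and because $\lambda_kr_k\eta^{-1/p}\leq\lambda_k\to0$. The integer it provides is the degree $\kappa$.

\medskip

{\bf Step 4} (The energy of the slab). By \eqref{eq: good}, the average of $f_k$ over $B^{n-2}_{\rho_k}(y_k)$ tends to $\theta$. We split this average according to the value of $t$.
\begin{itemize}
\item The region $t<\rho_k$ lies in a ball of radius $2\rho_k$. By \eqref{eq: density}, it contributes at most $C(n)\rho_k^\eta=C(n)\tau$.
\item By \eqref{eq: near}, the region $\rho_k\leq t\leq\eta$ contributes
\[
(\kappa^2+o(1))\,\eta\int_{\rho_k}^\eta t^{1-p}\,\d t=\kappa^2(1-\tau)+o(1).
\]
\item By \eqref{eq: far}, the region $t>\eta$ contributes at most $C(2^\eta-\eta^\eta)+C\lambda_k^p=o(1)$.
\end{itemize}
Altogether,
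\[
\kappa^2(1-\tau)\leq\theta\leq\kappa^2(1-\tau)+C(n)\tau .
\]
If $C(n)\tau<1$, the condition $1\leq\theta<2$ forces $\kappa^2=1$, and then $\theta\leq1+C(n)\tau$. Since $\tau$ can be taken arbitrarily small, $\theta=1$. As $S_k\to P$, the degree on $\{0\}\times\partial D_1$ equals $\kappa$ for large $k$.
\end{proof}

\begin{proof}[Proof of Theorem B]
At $\Hh^{n-2}$-a.e.\ $x\in\Sigma$, the limit measure in \eqref{eq: Stern} has tangent measure $\theta(x)\Hh^{n-2}\res T_x\Sigma$. Choose normal coordinates at $x$ with $T_x\Sigma=P$. Let $\lambda_k\to0$ so slowly that $\lambda_k^{\eta}\to1$ and the maps $w_k=u_k(\lambda_k\,\cdot)$ satisfy $\mu_{w_k}\rightharpoonup\theta(x)\Hh^{n-2}\res P$. Theorem \ref{thm: gap} then excludes $1<\theta(x)<2$. All the values in $\{1\}\cup[2,\infty)$ occur, by Theorem A and Remark \ref{rem: endpoints}.
\end{proof}

\section{The Ginzburg--Landau and fractional relaxations}\label{sec: other}

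We return to the notation of Section \ref{sec: knots} and fix
\[
a\coloneqq1/(N\log N).
\]
Given $\theta>2$, choose $m\geq2$ and $\tau\in(0,1)$ with $\theta=\Theta(\tau)$. Both families in Theorem C will be minimisers in the class \eqref{eq: equiv}. Their energy densities are $G$-invariant. As in the proof of Theorem \ref{thm: S3}, it is then enough to prove two bounds on the normalised energy: in the limit it is at most $2\pi\theta$ on $\s^3$, and at least $2\pi\theta$ on every neighbourhood of $\gamma$.

\subsection{Energy bounds for equivariant maps}

\begin{lemma}\label{lem: GL upper}
For every $\eps\in(0,1]$ there is a $G$-invariant Lipschitz function $\rho\colon\s^3\to[0,1]$ such that
\[
\int_{\s^3}\frac{|\d(\rho v_a)|^2}2+\frac{(1-\rho)^2}{\eps^2}\leq2\pi^2\Big[m^2\log\frac1{\max\{a,\eps\}}+\Big(1+\frac C{\log N}\Big)m\log_+\frac a\eps\Big]+C .
\]
\end{lemma}
\begin{proof}
If $\eps>a$, take $\rho=\min\{1,(r/\eps-3)_+\}$ and use that $|\d v_a|=m/\sin r$ on the support of $\rho$.

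If $\eps\leq a$, take $\rho=\min\{1,a\delta/\eps\}$ for $r\leq3a$, and $\rho=1$ elsewhere. Since $Na\leq1$, we have $|\d\rho|\leq C/\eps$. The set $\{\rho<1\}$ has volume $O(\eps^2)$ and contributes $O(1)$. By \eqref{eq: dva}, the rest of $\{r\leq3a\}$ contributes at most $2\pi^2(1+CNa)\,m\log(a/\eps)+C$. The region $\{r>3a\}$ contributes at most $2\pi^2m^2\log(1/a)+C$.
\end{proof}

\begin{lemma}\label{lem: GL lower}
Let $\eps\to0$ and $\ell\coloneqq|\log\eps|$, and suppose that $\ell^{-1}\log N\to b\in(0,\infty)\setminus\{1\}$. For any equivariant maps $v\in C^1(\s^3,\C)$, depending on $\eps$, and any $\varrho\in(0,1)$,
\[
\liminf\frac1\ell\int_{\{r<\varrho\}}e_\eps(v)\geq2\pi^2\big[m^2\min\{b,1\}+m(1-b)_+\big].
\]
\end{lemma}
\begin{proof}
We may assume that the integral is $O(\ell)$. By equivariance, all the discs $\{\psi=\text{const}\}$ carry the same energy, and
\begin{equation}\label{eq: Killing}
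N\partial_\phi v+m\,\partial_\psi v=imNv .
\end{equation}
If $b>1$, set $R=\eps\ell$. If $b<1$, choose by averaging $R\in[\ell/N,\ell^2/N]$ such that
\begin{equation}\label{eq: circle}
R^2\int_0^{2\pi}e_\eps(v)(R,\phi,0)\,\d\phi\leq\frac{C\ell}{\log\ell}.
\end{equation}
In both cases $RN\to\infty$ and $R/\eps\to\infty$.

By \eqref{eq: Killing}, we have $|\d v|^2\geq q|v|^2$ with $q=m^2/(\sin^2r+m^2N^{-2})$. Minimising in $|v|^2$, we find
\[
e_\eps(v)\geq\frac q2-\frac{\eps^2q^2}4=(1-o(1))\frac{m^2}{2\sin^2r}\qquad\text{for }r\geq R .
\]
The region $\{R<r<\varrho\}$ therefore contributes at least $2\pi^2m^2\min\{b,1\}\,\ell-o(\ell)$. This settles the case $b>1$.

Let $b<1$. On the circle $\{r=R,\psi=0\}$, relations \eqref{eq: Killing} and \eqref{eq: circle} give
\[
\int|\partial_\phi v-imv|^2\d\phi\leq\frac{C\ell}{N^2R^2}\to0,\qquad
\int(1-|v|^2)^2\d\phi\leq\frac{C\eps^2\ell}{R^2\log\ell}\to0 .
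\]
So on this circle $v=\rho\,e^{i(m\phi+\varphi)}$, where $\varphi$ is real and periodic, $\rho\to1$ uniformly, and $\rho',\varphi'\to0$ in $L^2$.

Extend $v(\cdot,\psi=0)$ from $D_R$ to the Euclidean disc $D_{2R}$ by interpolating, linearly in $r$, from $\rho$ to $1$ and from $\varphi$ to its mean $c$. This costs $O(\ell/\log\ell)$. The extension has boundary values $e^{i(m\phi+c)}$, so by \cite{BBH} its energy is at least $\pi m\log(R/\eps)-C$. Integrating in $\psi$, the region $\{r<R\}$ contributes at least $2\pi^2m(1-b)\ell-o(\ell)$.
\end{proof}

\subsection{Proof of Theorem C for Ginzburg--Landau}
Choose $N=N(\eps)$ with $\ell^{-1}\log N\to1-\tau$. Let $v_\eps$ minimise $\int e_\eps$ among the equivariant maps in $H^1(\s^3,\C)$. These maps form the fixed subspace of an isometric action of $G$ that preserves the energy. Averaging test functions over $G$, we see that $v_\eps$ solves the Ginzburg--Landau equation, and so it is smooth.

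Since $(1-\rho^2)^2\leq4(1-\rho)^2$ on $[0,1]$, Lemma \ref{lem: GL upper} gives $\int e_\eps(v_\eps)\leq(2\pi^2\theta+o(1))\ell$. Lemma \ref{lem: GL lower} gives the matching lower bound on every neighbourhood of $\gamma$.\qed

\subsection{Proof of Theorem C for fractional harmonic maps}
Now let $s\in(\frac12,1)$ and $\eta\coloneqq2-2s$, and choose $N=N(s)$ with $N^{-\eta}\to\tau$. We compare the fractional energy with Ginzburg--Landau energies, in the spirit of \cite{CFP24}.

For $u\colon\s^3\to\s^1$ and $t>0$ let $u^t\coloneqq(1-t\Delta)^{-1}u$. Then $|u^t|\leq1$, and $u^t$ attains
\[
Q_t(u)\coloneqq\min_{v\in H^1}\int_{\s^3}|\d v|^2+\frac{|v-u|^2}t .
\]
The resolvent has a Markov kernel and $|u|=1$. The identity $\lambda^s=\frac{\sin\pi s}\pi\int_0^\infty\frac{\lambda}{1+t\lambda}t^{-s}\d t$ and the substitution $\sigma=t^{1-s}$ therefore give
\begin{equation}\label{eq: resolvent}
e^s(u)=c_s\int_0^\infty q_t\,\d\sigma,\qquad q_t\coloneqq\frac{1-u\cdot u^t}t\geq0,\qquad c_s\coloneqq\frac{\sin\pi s}{\pi(1-s)}\to1 .
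\end{equation}
From $u-u^t=-t\Delta u^t$ we get
\begin{equation}\label{eq: qt}
q_t=|\d u^t|^2+\frac{|u^t-u|^2}t-\frac12\Delta|u^t|^2 .
\end{equation}
In particular, $\int q_t=Q_t(u)$.

\medskip

{\bf Step 1} (Upper bound). Since $Q_t\leq C/t$, the range $t>1$ contributes $O(\eta)$ to the energy. For $t\leq1$ we apply Lemma \ref{lem: GL upper} with $\eps=\sqrt t$, so that $\eps^\eta=\sigma$. As $a^\eta\to\tau$, we obtain
\[
\limsup_{s\to1}\frac\eta{2\pi}\int e^s(v_a)\leq2\pi\int_0^1L(\sigma)\,\d\sigma,\qquad
L(\sigma)\coloneqq m^2\log\frac1{\max\{\tau,\sigma\}}+m\log_+\frac\tau\sigma .
\]
A direct computation gives $\int_0^1L=m^2(1-\tau)+m\tau=\theta$.

\medskip

{\bf Step 2} (Existence and stationarity). By Step 1 and the direct method, for $s$ close to $1$ the energy has a minimiser $u_s$ among the equivariant maps in $H^s(\s^3,\s^1)$. It satisfies the same upper bound.

The operator $(-\Delta)^s$ is pseudodifferential of order $2s$. Hence the energies of $e^{it\varphi}u_s$ and $u_s\circ\Phi_t$ are differentiable at $t=0$, and the derivatives are continuous linear functionals of the smooth function $\varphi$ and of the generator $X$ of $\Phi_t$. These functionals are $G$-invariant. They vanish on invariant $\varphi$ and $X$, because such variations preserve equivariance. By averaging, they vanish identically.

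\medskip

{\bf Step 3} (Lower bound). Let $u=u_s$. Fix $\sigma\in(0,1)\setminus\{\tau\}$, and put $t=\sigma^{2/\eta}$ and $\eps=\sqrt{2t}$. The map $u^t$ is equivariant and lies in $H^{2+s}\subset C^1$. Since $|u^t-u|\geq1-|u^t|\geq(1-|u^t|^2)/2$, we have
\[
|\d u^t|^2+\frac{|u^t-u|^2}t\geq2e_\eps(u^t).
\]
Moreover $\eta\ell\to\log(1/\sigma)$ and $\ell^{-1}\log N\to\log\tau/\log\sigma$.

Let $\xi\geq0$ be smooth and equal to $1$ near $\gamma$. When tested with $\xi$, the last term of \eqref{eq: qt} is bounded by $\int|\Delta\xi|$. Lemma \ref{lem: GL lower} thus gives
\[
\liminf_{s\to1}\frac\eta{2\pi}\int\xi\,q_t\geq2\pi L(\sigma).
\]
By \eqref{eq: resolvent} and Fatou's lemma, $\liminf\frac\eta{2\pi}\int\xi\,e^s(u_s)\geq2\pi\theta$. This completes the proof.\qed

\appendix

\section{The limiting energy levels on $\s^3$}\label{app}

\begin{corollary}
The finite limits of $\mu_{u_k}(\s^3)$, among all sequences of stationary $p_k$-harmonic maps $u_k\colon\s^3\to\s^1$ with $p_k\nearrow2$, form the set $\{0,2\pi\}\cup[4\pi,\infty)$.
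\end{corollary}
\begin{proof}
Constant maps, Theorem A and Remark \ref{rem: endpoints} give all these values. Conversely, let $L\in(0,4\pi)$ be a limit. Since $h=0$ in \eqref{eq: Stern}, the limit varifold has mass $L$. The monotonicity formula for its cone in $\R^4$ shows that its density is at most $L/2\pi<2$ at every point.

By Theorem B the varifold has multiplicity one. By \cite{AA76} it is then a finite geodesic net, and the density at a vertex is half the number of edges meeting there. So every vertex is a triple junction.

Suppose that there is a vertex. We apply Theorem \ref{thm: gap} at one point of each of its three edges, with scales $\lambda_k$ much larger than the Hausdorff distance between $\Sing(u_k)$ and $\Sigma$. Along a subsequence, $u_k$ has degree $\pm1$ around each edge. Three small meridians of these edges bound a sphere with three holes, on which $u_k$ is continuous for large $k$. The three degrees must then sum to zero, which is impossible.

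Hence $\Sigma$ is a union of great circles, and $L=2\pi$.
\end{proof}

\end{document}
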